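\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\shd}{\mathcal{D}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shr}{\mathcal{R}}
\newcommand{\shs}{\mathcal{S}}
\newcommand{\shx}{\mathcal{X}}
\newcommand{\shz}{\mathcal{Z}}
\newcommand{\stkg}{\mathsf{G}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\shend}{\mathcal{E}nd}
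\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Chern numbers of Lagrangian subvarieties]
{On the Chern numbers of Lagrangian subvarieties of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subvariety of a hyperk\"ahler manifold $X$ is Lagrangian if it has half the
dimension of $X$ and the symplectic form vanishes on it. For $X$ projective, of
any dimension and deformation type, we prove that $c_2(X)$ has non-negative
degree on every Lagrangian subvariety which is not uniruled. For a smooth
subvariety this is the inequality $c_1^2\leq 2c_2$. It strengthens the
Miyaoka--Yau inequality, and its constant is optimal in every dimension. We then
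show that, if the canonical bundle is ample, equality forces the fundamental
group to be infinite and the rational Pontryagin classes to vanish. The proofs
use a quantization of $X$ at a $p$-th root of unity.
\end{abstract}

\maketitle

\section*{Introduction}

Our subject is the geography problem for Lagrangian subvarieties: what does a
Lagrangian embedding in a compact hyperk\"ahler manifold impose on the Chern
numbers of a variety?

To be specific, let $X$ be a projective hyperk\"ahler manifold of dimension
$2n\geq4$, \emph{i.e.} a simply connected complex projective manifold such that
$H^0(X;\Omega^2_X)$ is spanned by an everywhere non-degenerate form $\sigma$. An
irreducible subvariety $L\subset X$ is Lagrangian if $\dim L=n$ and $\sigma$
vanishes on its smooth locus. Any constraint on $L$ has to be of a global
nature, because every manifold is Lagrangian in its own cotangent bundle.

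The known examples include manifolds with negative, trivial and positive
canonical class (see~\cite{AC}). Mboro~\cite{Mb} found topological restrictions
on Lagrangian surfaces which are general in a suitable sense, and
Ottem~\cite{Ot} studied their classes in the effective cone. For arbitrary $X$,
however, we know of no earlier bound for $c_1^2$ in terms of $c_2$ apart from
those which ignore the embedding. If $L$ is smooth and $K_L$ is ample, this is
the Miyaoka--Yau inequality~\cite{Ya}
$$
c_1(L)^2\cdot K_L^{n-2}\leq \Big(2+\frac2n\Big)\,c_2(L)\cdot K_L^{n-2}.
$$

We determine the optimal constant. Our main result (Theorem~\ref{th:main}) says
that, if $L$ is not uniruled, then
$$
c_2(X)\cdot L\cdot H_1\cdots H_{n-2}\geq0
$$
for all nef divisors $H_i$ on the normalization of $L$. Nothing is assumed about
the singularities of $L$ or the deformation type of $X$. For smooth $L$ the
inequality reads
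$$
c_1(L)^2\cdot H_1\cdots H_{n-2}\leq 2\,c_2(L)\cdot H_1\cdots H_{n-2}.
$$
The constant $2$ cannot be lowered for any $n$, and $\PP^n$ shows that some
hypothesis on $L$ is needed. We also study the case of equality when $K_L$ is
ample (Theorem~\ref{th:equality}).

The constant comes from positive characteristic. Frobenius direct images of line
bundles tend to be semistable when the cotangent bundle is
positive~\cite{XSun}, and their discriminant is a positive multiple of
$2c_2-c_1^2$. This was used in~\cite[Theorem 7.1]{HSun} to show that Bogomolov's
inequality fails in characteristic $p$ on certain surfaces with $c_1^2>2c_2$. We
prove that on a Lagrangian subvariety such a direct image, up to a small
modification, is the reduction of a bundle in characteristic $0$, where
Bogomolov's inequality does hold.

To obtain this bundle, we deform the algebra $F_*\sho_Y$ on an ordinary
reduction $Y$ of $X$ to an Azumaya algebra on $X$, and this algebra splits on
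Lagrangians. The deformation is locally a quantum torus at a $p$-th root of
unity. As in Kashiwara's quantization of contact manifolds~\cite{Ka}, the local
models first glue only as a stack. We pass from the stack to a sheaf of algebras
by removing one obstruction for each step of a filtration, as
in~\cite[\S5.1]{Po}.

These algebras are mixed characteristic analogues of the Frobenius-constant
quantizations of Bezrukavnikov and Kaledin~\cite{BeK}. On manifolds of
$K3^{[n]}$-type, bundles with the same rank and discriminant were constructed in
a different way by O'Grady~\cite{OG} and Markman~\cite{Mar}. The signature of
surfaces with a Lagrangian image in an abelian fourfold was studied
in~\cite{BNP,BPS}.

\medskip

Here is the plan. Section~\ref{se:lag} collects what we need on Lagrangian
subvarieties and slopes. Section~\ref{se:orders} introduces the local models,
which we call Frobenius orders. Section~\ref{se:symbols} produces a Brauer class
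which is locally represented by such an order, and Section~\ref{se:gerbe}
constructs a global order (Theorem~\ref{th:order}). In Section~\ref{se:vs} we
restrict this order to a Lagrangian and deduce the results above.

\medskip
\noindent
{\bf Notation and conventions}
We set $k=\overline{\F}_p$ and $W=W(k)$. The letter $K$ stands for a finite
extension of $W[1/p]$, with ring of integers $\sho_K$ and uniformizer $\varpi$.

On a reduced $\F_p$-scheme $Y$, $F$ is the absolute Frobenius and $\sho_Y^{1/p}$
is the $\sho_Y$-algebra $F_*\sho_Y$. Its only $\sho_Y$-algebra endomorphism is
the identity. For $Y$ smooth over $k$, we write $Z\Omega^q$ and $B\Omega^q$ for
the sheaves of closed and of locally exact $q$-forms, $\Car$ for the Cartier
operator, and $\Omega^q_{\log}$ for the \'etale sheaf generated by the forms
$\dlog u_1\wedge\dots\wedge\dlog u_q$. Cohomology of schemes is \'etale unless
otherwise indicated. For a vector bundle $M$ we set $\Delta(M)=c_2(\shend M)$.

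\section{Lagrangian subvarieties}\label{se:lag}

In this section $(X,\sigma)$ is a projective hyperk\"ahler manifold of dimension
$2n\geq4$. Recall that $H^*(X;\sho_X)=\C[\bar\sigma]/(\bar\sigma^{n+1})$.

\subsection{Chern classes and Brauer classes}
For a smooth Lagrangian $L\subset X$, the form $\sigma$ gives an exact sequence
$0\to T_L\to T_X|_L\to\Omega^1_L\to0$. Hence
\begin{equation}\label{eq:c2}
c_2(X)|_L=2c_2(L)-c_1(L)^2.
\end{equation}

\begin{example}\label{ex:sym}
Let $C$ be a smooth curve of genus $g$ on a projective K3 surface $S$. Every
$g\geq0$ occurs. The symmetric product $L=C^{(n)}$ is a smooth Lagrangian in the
Hilbert scheme $S^{[n]}$.

(i) If $g=0$, then $L=\PP^n$ and $2c_2-c_1^2=-(n+1)h^2$, where $h$ is the
hyperplane class.

(ii) Let $g>n+1$. Denote by $x$ the ample class of $C^{(n-1)}\subset L$ and by
$\theta$ the pull-back of the theta divisor. By~\cite{Mac},
$$
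K_L=\theta+(g-n-1)x,\qquad 2c_2-c_1^2=(g-n-1)x^2+2x\theta,
$$
and $x^{n-j}\theta^j=g!/(g-j)!$. Thus $K_L$ is ample and, as $g\to\infty$,
$$
K_L^n\sim(2g)^n,\qquad (2c_2-c_1^2)\cdot K_L^{n-2}\sim 3g\,(2g)^{n-2}.
$$
So the ratio of $c_1^2\cdot K_L^{n-2}$ to $c_2\cdot K_L^{n-2}$ tends to $2$.
\end{example}

The following lemma is where the Lagrangian condition enters the proof.

\begin{lemma}\label{le:split}
Let $f\colon Z\to X$ be a morphism from a projective manifold with
$f^*\sigma=0$. Let $p$ be a prime such that $H^3(X;\Z)$ has no $p$-torsion, and
let $\mathcal A$ be an Azumaya algebra of degree $p^n$ on $X$. Then
$f^*\mathcal A\simeq\shend M$ for a vector bundle $M$ of rank $p^n$.
\end{lemma}

\begin{proof}
We work in the analytic topology. The class of $\mathcal A$ in
$H^2(X;\sho_X^\times)$ is killed by $p^n$, so its image in $H^3(X;\Z)$ vanishes
and it comes from $H^2(X;\sho_X)=\C\bar\sigma$. Since $f^*\bar\sigma=0$, the
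class of $f^*\mathcal A$ is zero. One concludes by GAGA.
\end{proof}

\subsection{Slopes}
The next definition makes sense over any algebraically closed field.

\begin{definition}\label{de:pol}
A \emph{polarized resolution} of an $n$-dimensional projective variety $L$
consists of
\begin{itemize}
\item[(i)] a birational morphism $f\colon Z\to L$, with $Z$ smooth and
projective;
\item[(ii)] base point free linear systems on $Z$, with classes
$H_0,\dots,H_{n-2}$, whose general members intersect transversally in a
connected curve $\Gamma$;
\item[(iii)] an open subset $L^\circ\subset L$, over which $f$ is finite and
which contains $f(\Gamma)$ for general $\Gamma$;
\item[(iv)] an effective Cartier divisor $D$ on $L$ such that
$\sho_L(-D)\cdot f_*\sho_Z\subset\sho_L$ on $L^\circ$.
\end{itemize}
Given $\eps\in\Q$, we call it \emph{$\eps$-positive} if, for general $\Gamma$,
the class $\sho(1)+\eps\cdot(\text{fibre})$ is ample on the bundle
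$\PP(\Omega^1_Z|_\Gamma)$ of rank one quotients.
\end{definition}

All these conditions, $\eps$-positivity for a fixed $\eps$ included, spread out
from the generic fibre of a family to a dense open subset of the base.

For a torsion-free sheaf $G$ on $Z$ we set $\deg G=c_1(G)\cdot\Gamma$, and we
write $\mu$, $\mu_{\max}$, $\mu_{\min}$ for the corresponding slope and extreme
Harder--Narasimhan slopes. A general $\Gamma$ avoids any given closed subset of
codimension $2$ and meets any given dense open subset. In particular the slopes
of $G$ depend only on its restriction to $f^{-1}(L^\circ)$, up to codimension
$2$.

\begin{proposition}\label{pr:miyaoka}
Let $L$ be a complex projective variety and let $H_0,\dots,H_{n-2}$ be ample
divisors on its normalization.
\begin{itemize}
\item[(i)] If $L$ is not uniruled, it has a polarized resolution, with classes
the pull-backs of positive multiples of the $H_i$, which is $\eps$-positive for
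all $\eps>0$.
\item[(ii)] If $L$ is smooth and all the $H_i$ equal $K_L$, one may take $Z=L$
and $D=0$, and the resolution is $\eps$-positive for some $\eps<0$.
\end{itemize}
\end{proposition}

\begin{proof}
Take for $Z$ a resolution which is an isomorphism over the smooth locus of the
normalization. Let $L^\circ$ be the complement of the image of the singular
locus of the normalization, and define $D$ by a non-zero section of a twist of
the conductor ideal. Let $\Gamma$ be a general intersection of large multiples
of the $H_i$. By Miyaoka's generic semipositivity
theorem~\cite[Corollary 8.6]{Mi} and the restriction theorem (see~\cite[\S5]{La}),
$\Omega^1_Z|_\Gamma$ is nef when $L$ is not uniruled. This gives (i). In case
(ii), $\Omega^1_L$ is semistable because $L$ is K\"ahler--Einstein~\cite{Ya}. So
$\Omega^1_L|_\Gamma$ is semistable of positive degree, hence ample.
\end{proof}

We use Bogomolov's inequality in the following form.

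\begin{theorem}[cf. {\cite[Theorem 5.1]{La}}]\label{th:bog}
In characteristic $0$, every vector bundle $M$ of rank $r$ on a polarized
resolution satisfies
$$
(H_0\cdot\Gamma)\,\big(\Delta(M)\cdot H_1\cdots H_{n-2}\big)\geq
-r^2\big(\mu_{\max}(M)-\mu_{\min}(M)\big)^2.
$$
\end{theorem}

\section{Frobenius orders}\label{se:orders}

We now describe the local models of our quantization. Throughout this section
$R$ is the strict henselization of a smooth $\sho_K$-scheme at a point of its
special fibre. We set $\bar R=R/\varpi R$ and $S=\bar R^{1/p}$. These three
rings are regular and local.

\begin{definition}
A \emph{Frobenius order} over $R$ is an $R$-algebra $\Lambda$, free of finite
rank as a module, such that $\Lambda/\varpi\Lambda\simeq S$ as an
$\bar R$-algebra and $\Lambda[1/p]$ is an Azumaya algebra over $R[1/p]$. Sheaves
of Frobenius orders are defined in the same way, with ``locally free'' in place
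of ``free''.
\end{definition}

The isomorphism $\Lambda/\varpi\Lambda\simeq S$ is unique, and $\Lambda$ is a
local ring. The notion is stable under finite extensions of $K$. As $S$ is a
domain, a product of two elements of $\Lambda\setminus\varpi\Lambda$ is not in
$\varpi\Lambda$. It follows that
\begin{equation}\label{eq:units}
\Lambda[1/p]^\times=\varpi^{\Z}\times\Lambda^\times.
\end{equation}

\begin{example}\label{ex:torus}
Let $\zeta\in K$ be a primitive $p$-th root of unity. Suppose that
$x_1,y_1,\dots,x_n,y_n\in R^\times$ reduce to elements whose differentials form
a basis of $\Omega^1_{\bar R}$. Let $\Lambda(x,y)$ be the tensor product over
$R$ of the algebras
$$
R\langle X_i,Y_i\rangle/(X_i^p-x_i,\ Y_i^p-y_i,\ X_iY_i-\zeta Y_iX_i),
\qquad 1\leq i\leq n.
$$
Modulo $\varpi$ we have $\zeta=1$, and we are adjoining the $p$-th roots of a
$p$-basis of $\bar R$. After inverting $p$ we get a product of symbol algebras.
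So $\Lambda(x,y)$ is a Frobenius order.
\end{example}

A Frobenius order is determined by its Brauer class, in the following strong
sense.

\begin{lemma}\label{le:unique}
Let $\Lambda_1,\Lambda_2$ be Frobenius orders over $R$, and let $Q$ be an
invertible $(\Lambda_1[1/p],\Lambda_2[1/p])$-bimodule on which $R$ acts
centrally. Then $Q$ has an element $g$ which is a basis on either side and
satisfies $\Lambda_1g=g\Lambda_2$.
\end{lemma}

\begin{proof}
{\em First step.}
Let $E$ be the fraction field of $R$ and let $\eta=\varpi R$. Every element of
$\Lambda_{i,\eta}\setminus\varpi\Lambda_{i,\eta}$ is a unit. Hence
$\Lambda_i\otimes E$ is a division algebra, and $\Lambda_{i,\eta}$ is the set of
its elements whose norm lies in $R_\eta$. A non-zero $g_0\in Q\otimes E$ is a
basis on either side, so it defines an $E$-isomorphism between the two division
algebras. This isomorphism preserves norms, whence
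$\Lambda_{1,\eta}g_0=g_0\Lambda_{2,\eta}$. Set
$$
T=Q\cap g_0\Lambda_{2,\eta}.
$$
This is a $(\Lambda_1,\Lambda_2)$-bimodule with $T[1/p]=Q$. It is finite over
$R$: an embedding $Q\subset R[1/p]^m$ sends it into $\varpi^{-c}R^m$ for some
$c$.

The module $I=T/\varpi T$ embeds in
$g_0\Lambda_{2,\eta}/\varpi g_0\Lambda_{2,\eta}$, so it is a non-zero fractional
ideal of $S=\Lambda_2/\varpi\Lambda_2$. The left action of
$\Lambda_1/\varpi\Lambda_1$ is given by an $\bar R$-algebra map
$S\to\End_S(I)=S$, which must be the identity. If $I$ is free over $S$, then by
Nakayama's lemma a lift $g$ of a generator satisfies $\Lambda_1g=T=g\Lambda_2$,
and we are done. The same holds after localizing at a prime containing $\varpi$.

{\em Second step.}
Suppose that $I$ is not free. Localize $R$ at a prime which is minimal among
those where $I$ is not free, and keep the notation. Let $\m$ be the maximal
ideal and $d=\dim\bar R$. Since $I$ is torsion-free, $d\geq2$.

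If $d=2$, then $I$ has projective dimension $1$ over $S$. Its minimal resolution
lifts to a resolution $0\to\Lambda_2^a\to\Lambda_2^b\to T\to0$ with $a>0$, whose
matrix has entries in the maximal ideal of $\Lambda_2$. By Nakayama's lemma,
$\Ext^1_{\Lambda_2}(T,T)\neq0$. This module vanishes after inverting $p$,
because $Q$ is projective, so it has non-zero $\varpi$-torsion. But its
$\varpi$-torsion is the cokernel of $\End_{\Lambda_2}(T)\to\End_S(I)=S$, and
$\Lambda_1$ already maps onto $S$. This is a contradiction.

Let $d\geq3$. The double dual of $I$ is free, as $S$ is factorial, and
$I^{**}/I$ is non-zero of finite length. Hence $H^1_\m(I)\neq0$ and
$H^2_\m(I)=0$. Since $T$ has depth at least $2$, there is an exact sequence
$$
0\to H^1_\m(I)\to H^2_\m(T)\xrightarrow{\ \varpi\ }H^2_\m(T)\to0.
$$
Now $T$ is locally free on the punctured spectrum of $R$ and $\dim R>2$, so
$H^2_\m(T)$ has finite length by local duality. A surjective endomorphism of
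such a module is injective, and this is again a contradiction.
\end{proof}

\section{Brauer classes on ordinary reductions}\label{se:symbols}

Our aim here is a Brauer class which is represented by Example~\ref{ex:torus}
near every point of the special fibre.

\subsection{Admissible models}

\begin{definition}\label{de:adm}
Let $\shx$ be a smooth projective $W$-scheme of relative dimension $2n$, with
connected special fibre $Y$. Let $b$ be the second Betti number of its geometric
generic fibre. We say that $\shx$ is \emph{admissible} if
\begin{itemize}
\item[(i)] $H^1(Y;\sho_Y)$, $H^3(Y;\sho_Y)$ and $H^0(Y;\Omega^1_Y)$ vanish,
while $H^2(Y;\sho_Y)$ is a line on which $F$ is bijective;
\item[(ii)] $H^0(Y;\Omega^2_Y)$ is spanned by an everywhere non-degenerate form
which is not locally exact;
\item[(iii)] $\dim H^1(Y;\Omega^1_Y)=b-2$, and the slope $1$ has multiplicity
$b-2$ in $H^2_{\mathrm{crys}}(Y/W)[1/p]$.
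\end{itemize}
\end{definition}

The proof of the next lemma is the argument used for K3 surfaces in~\cite{BZ},
which goes back to Ogus.

\begin{lemma}\label{le:primes}
Let $X$ be a projective hyperk\"ahler manifold defined over a number field.
After a finite extension of this field, $X$ has an admissible model at
infinitely many primes of degree one.
\end{lemma}

\begin{proof}
Fix a prime $\ell>2b$, and enlarge the field so that its Galois group acts
trivially on $H^2(X_{\overline\Q};\Z_\ell(1))/\ell$. After discarding finitely
many primes, the reduction $Y$ is smooth, it has the Hodge and de Rham numbers
of $X$, the form $\sigma$ stays non-degenerate, and the $n$-th power of a
generator of $H^2(Y;\sho_Y)$ generates $H^{2n}(Y;\sho_Y)$. The crystalline
cohomology of $Y$ is then torsion-free.

For a prime with residue field $\F_p$, let $a_p\in\Z$ be the trace of Frobenius
on $H^2$. It is the same in $\ell$-adic and in crystalline cohomology~\cite{KM}.
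If $p$ divides $a_p$, then $|a_p/p|\leq b$ and $a_p/p\equiv b\bmod\ell$, so
$a_p/p=b$. Suppose that this happens for almost all primes of degree one. By
Chebotarev's theorem, $H^2(X_{\overline\Q};\Q_\ell(1))$ then has trivial
semisimplification. This contradicts the Hodge--Tate decomposition~\cite{Fa},
since $h^{2,0}\neq0$. So $p\nmid a_p$ for infinitely many primes, and we check
that these are admissible.

Frobenius kills the first step of the Hodge filtration of
$H^2_{\mathrm{dR}}(Y)$. Hence $a_p$ is congruent modulo $p$ to its trace on
$H^2(Y;\sho_Y)$, which gives (i). It follows that $F$ is bijective on
$H^{2n}(Y;\sho_Y)$. By duality $\Car(\sigma^n)\neq0$, which gives (ii). Finally,
$0$ is a slope because $p\nmid a_p$. The Newton polygon lies above the Hodge
polygon~\cite{Maz}, so all the other slopes are at least $1$. The eigenvalues of
Frobenius are permuted by $\alpha\mapsto\bar\alpha=p^2/\alpha$, so exactly one
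slope is greater than $1$. This gives (iii).
\end{proof}

\begin{lemma}\label{le:coh}
If $\shx$ is admissible, then
\begin{itemize}
\item[(i)] $H^0(Y;B\Omega^2)=0$, and $H^j(Y;B\Omega^1)=0$ for $j\leq2$;
\item[(ii)] $\dim_{\F_p}H^1(Y;\Omega^1_{\log})\leq b-2$;
\item[(iii)] $\Br(Y)=H^2(Y;\sho_Y^\times)$ is $p$-divisible.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This follows from Definition~\ref{de:adm} and from
$B\Omega^1\simeq\sho_Y^{1/p}/\sho_Y$.

(ii) Consider the maps $\iota,\Car\colon H^1(Y;Z\Omega^1)\to H^1(Y;\Omega^1_Y)$,
where $\iota$ is induced by the inclusion. The first is $k$-linear. The second
is $p^{-1}$-linear, and injective by (i), so $\dim_kH^1(Y;Z\Omega^1)\leq b-2$.
Since $H^0(Y;\Omega^1_Y)=0$, the exact sequence
$$
0\to\Omega^1_{\log}\to Z\Omega^1\xrightarrow{1-\Car}\Omega^1_Y\to0
$$
identifies $H^1(Y;\Omega^1_{\log})$ with the kernel of $\iota-\Car$. Let
$\sum a_jv_j=0$, with $a_1=1$, be a shortest $k$-linear relation in a given
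subset of this kernel. Applying $\iota$ gives $\Car(\sum a_j^pv_j)=0$, hence
$\sum a_j^pv_j=0$. By minimality all the $a_j$ lie in $\F_p$. So
$\F_p$-independent elements of the kernel are $k$-independent.

(iii) Let $\rho$ be the Picard number of $Y$. Since
$\Omega^1_{\log}\simeq\sho_Y^\times/p$, there is an exact sequence
$$
0\to\Pic(Y)/p\to H^1(Y;\Omega^1_{\log})\to\Br(Y)[p]\to0.
$$
Thus $\dim\Br(Y)[p]\leq b-2-\rho$. On the other hand,
by~\cite[II.5.5, II.5.8]{Il} the flat cohomology group $H^2(Y;\Z_p(1))$ has rank
equal to the multiplicity of the slope $1$, and it is an extension of the Tate
module $T_p\Br(Y)$ by $\mathrm{NS}(Y)\otimes\Z_p$. So $T_p\Br(Y)$ has rank
$b-2-\rho$. Therefore the $p$-primary part of the torsion group $\Br(Y)$ is
$(\Q_p/\Z_p)^{b-2-\rho}$.
\end{proof}

\subsection{Symbols}
We need a multiplicative form of Darboux's theorem.

\begin{lemma}\label{le:darboux}
Let $\bar R$ be the henselization of a smooth $k$-variety of dimension $2n$ at a
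closed point. Every non-degenerate $\omega\in\Omega^2_{\log}(\bar R)$ can be
written as $\sum_{i=1}^n\dlog x_i\wedge\dlog y_i$, with
$x_i,y_i\in\bar R^\times$.
\end{lemma}

\begin{proof}
Choose parameters $s_i,t_i$ such that $\omega=\sum ds_i\wedge dt_i$ at the
closed point. We first work in $k[[s,t]]$, and give weight $1$ to the parameters
and to their differentials. Start from $x_i=1+s_i$ and $y_i=1+t_i$. The form
$\delta=\omega-\sum\dlog x_i\wedge\dlog y_i$ is closed and fixed by $\Car$. Let
$\delta_w$ be its component of lowest weight, so that $w\geq3$. Since $\Car$
divides weights by $p$, we have $\Car\delta_w=0$. Thus $\delta_w$ is exact, say
$\delta_w=\sum(da_i\wedge dt_i+ds_i\wedge db_i)$ with $a_i,b_i$ homogeneous of
degree $w-1$. Replacing $x_i,y_i$ by $x_i(1+a_i),y_i(1+b_i)$ increases $w$. In
the limit we get a formal solution.

Now write each unknown in the form $\sum c_{\alpha\beta}^p\,s^\alpha t^\beta$,
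where all exponents are less than $p$. As $d(c^p)=0$, the required identity
becomes, after clearing denominators, a system of polynomial equations over
$\bar R$ in the $c_{\alpha\beta}$. By Artin approximation~\cite{Ar}, it has a
solution in $\bar R$ which agrees with the formal one at the closed point.
\end{proof}

Let $\shx$ be admissible, and let $K$ contain a primitive $p$-th root of unity
$\zeta$, which we use to trivialize Tate twists. Denote by $i$ and $j$ the
inclusions of $Y$ and of the generic fibre $X_K$ in $\shx_{\sho_K}$, and set
$\Psi^q=i^{-1}R^qj_*(\Z/p)$. If $R$ is the strict henselization at a point of
$Y$, the stalk of $\Psi^q$ at this point is $H^q(R[1/p];\Z/p)$. Two units $u,v$
of $R[1/p]$ define a symbol $\{u,v\}$ in the stalk of $\Psi^2$. We normalize
signs so that the Brauer class of $\Lambda(x,y)[1/p]$ is the image of
$\sum\{x_i,y_i\}$.

\begin{theorem}[cf. {\cite[Theorem 1.4, Corollary 1.4.1]{BK}}]\label{th:BK}
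For $q=1,2$, the sheaf $\Psi^q$ has a finite decreasing filtration
$(U^m)_{m\geq0}$ with the following properties.
\begin{itemize}
\item[(i)] $\mathrm{gr}^0\Psi^q\simeq\Omega^q_{\log}\oplus\Omega^{q-1}_{\log}$.
For $u,v\in R^\times$, the symbol $\{u,v\}$ is sent to
$(\dlog\bar u\wedge\dlog\bar v,0)$.
\item[(ii)] For $m\geq1$, $\mathrm{gr}^m\Psi^q$ is isomorphic to
$\Omega_Y^{q-1}$, to $B\Omega^q\oplus B\Omega^{q-1}$ or to $0$.
\item[(iii)] For $m\geq1$, there is a surjective additive map
$\Omega^1_Y\oplus\sho_Y\to\mathrm{gr}^m\Psi^2$ which, for $a\in R$ and
$u\in R^\times$, sends $(\bar a\dlog\bar u,0)$ to $\{1+\varpi^ma,u\}$ and
$(0,\bar a)$ to $\{1+\varpi^ma,\varpi\}$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{pr:class}
Let $\shx$ be admissible. There exist $K$ and $\alpha\in\Br(X_K)$ such that, for
the henselization $R$ of $\shx_{\sho_K}$ at any closed point of $Y$, the
restriction of $\alpha$ to $R[1/p]$ is the class of $\Lambda[1/p]$ for some
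Frobenius order $\Lambda$ over $R$.
\end{proposition}

\begin{proof}
{\em First step.}
Take $K$ so large that $H^2(X_K;\Z/p)$ maps onto $H^2(X_{\overline K};\Z/p)$.
Then it has dimension at least $b$. By proper base change there is a spectral
sequence
$$
H^s(Y;\Psi^q)\Rightarrow H^{s+q}(X_K;\Z/p).
$$
The Artin--Schreier sequence gives $H^1(Y;\Z/p)=0$ and $\dim H^2(Y;\Z/p)\leq1$.
By Theorem~\ref{th:BK} and Lemma~\ref{le:coh}, we have
$\dim H^1(Y;\Psi^1)\leq b-2$, and $H^0(Y;\Psi^2)$ injects into
$H^0(Y;\mathrm{gr}^0\Psi^2)=H^0(Y;\Omega^2_{\log})$. Counting dimensions, we
find a class $\xi\in H^2(X_K;\Z/p)$ whose image in $\mathrm{gr}^0\Psi^2$ is
$(\omega,0)$ with $\omega\neq0$. By Definition~\ref{de:adm}~(ii), $\omega$ is
everywhere non-degenerate.

{\em Second step.}
Fix a closed point of $Y$. We claim that for every $m\geq1$ there are
$x_i,y_i,u\in R^\times$ such that
$\omega=\sum\dlog\bar x_i\wedge\dlog\bar y_i$ and
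$$
\xi-\sum_{i=1}^n\{x_i,y_i\}-\{u,\varpi\}\in U^m.
$$
For $m=1$ this follows from Lemma~\ref{le:darboux}. Assume it for some $m$. The
forms $\dlog\bar x_i,\dlog\bar y_i$ are a basis of $\Omega^1_{\bar R}$, because
$\omega$ is non-degenerate. By Theorem~\ref{th:BK}~(iii), the difference above
is congruent modulo $U^{m+1}$ to a sum
$$
\sum_i\big(\{1+\varpi^ma_i,y_i\}+\{x_i,1+\varpi^mb_i\}\big)
+\{1+\varpi^mc,\varpi\}.
$$
Multiply $x_i$, $y_i$, $u$ by $1+\varpi^ma_i$, $1+\varpi^mb_i$, $1+\varpi^mc$
respectively. The cross terms $\{1+\varpi^ma_i,1+\varpi^mb_i\}$ lie in
$U^{m+1}$, again by (iii). This proves the claim for $m+1$.

As the filtration is finite, we get $\xi=\sum\{x_i,y_i\}+\{u,\varpi\}$ on
$R[1/p]$. Replace $K$ by $K(\varpi^{1/p})$, a field which does not depend on the
point. The last symbol disappears, and we take for $\alpha$ the image of $\xi$.
\end{proof}

\section{Frobenius orders on admissible models}\label{se:gerbe}

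We use the language of gerbes, for which we refer to~\cite{Gi}. Recall that a
gerbe banded by an abelian sheaf $\mathcal B$ has a class in
$H^2(Y;\mathcal B)$, which vanishes exactly when the gerbe has a global object.

\subsection{The gerbe of local orders}
Let $\shx$, $K$ and $\alpha$ be as in Proposition~\ref{pr:class}. Denote by
$\shr$ the restriction to $Y_{\text{\'et}}$ of the structure sheaf of
$\shx_{\sho_K}$; its stalks are rings of the kind considered in
Section~\ref{se:orders}. Set $\shs=\sho_Y^{1/p}$. By Gabber's
theorem~\cite[\S4.2]{CTS}, $\alpha$ is the class of an Azumaya algebra on $X_K$.
Let $\shd$ be the Azumaya $\shr[1/p]$-algebra it induces.

\begin{definition}
We denote by $\stkg$ the stack in groupoids on $Y_{\text{\'et}}$ whose objects
are the pairs $(\Lambda,P)$, where $\Lambda$ is a sheaf of Frobenius orders over
$\shr$ and $P$ is an invertible $(\Lambda[1/p],\shd)$-bimodule on which $\shr$
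acts centrally. A morphism is a pair of compatible isomorphisms.
\end{definition}

\begin{proposition}
The stack $\stkg$ is a gerbe, and the sheaf of automorphisms of $(\Lambda,P)$ is
$\varpi^\Z\times\Lambda^\times$, acting on $\Lambda$ by conjugation.
\end{proposition}

\begin{proof}
Proposition~\ref{pr:class} provides an object over the henselization at each
closed point. Being of finite presentation, it extends to an \'etale
neighbourhood, and these neighbourhoods cover $Y$. A morphism
$(\Lambda_2,P_2)\to(\Lambda_1,P_1)$ amounts to a $\shd$-linear isomorphism
$g\colon P_2\to P_1$ with $\Lambda_1g=g\Lambda_2$. Such a $g$ exists locally, by
Lemma~\ref{le:unique} applied to the stalks of $\mathcal Hom_\shd(P_2,P_1)$. The
last assertion follows from~\eqref{eq:units}.
\end{proof}

\subsection{Existence}
We do not claim that $\stkg$ has a global object. Only the algebra $\Lambda$ is
needed, so we may divide by the central automorphisms.

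\begin{theorem}\label{th:order}
If $\shx$ is admissible, then $\shx_{\sho_K}$ carries a sheaf of Frobenius
orders for some $K$.
\end{theorem}

\begin{proof}
For $m\geq1$ and for each local object $(\Lambda,P)$, consider the normal
subgroup
$$
N_m=\varpi^\Z\cdot\shr^\times\cdot(1+\varpi^m\Lambda)
$$
of its sheaf of automorphisms. These subgroups are preserved by the isomorphisms
of $\stkg$. Let $\stkg_m$ be the gerbe associated with the prestack which has
the objects of $\stkg$ and whose morphisms are taken modulo $N_m$. Since $N_m$
acts trivially on $\Lambda/\varpi^m\Lambda$, a global object of $\stkg_m$
defines a sheaf of $\shr/\varpi^m\shr$-algebras $\Lambda_m$ on $Y$, which is
locally isomorphic to the algebras $\Lambda/\varpi^m\Lambda$.

{\em First step.}
The gerbe $\stkg_1$ is banded by $\shs^\times/\sho_Y^\times$. It is induced by
the gerbe with band $\shs^\times$ which one gets by dividing only by
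$\varpi^\Z(1+\varpi\Lambda)$. Hence its class comes from $H^2(Y;\shs^\times)$.
The isomorphism $\shs\simeq\sho_Y$, $a\mapsto a^p$, identifies the map
$H^2(Y;\sho_Y^\times)\to H^2(Y;\shs^\times)$ with multiplication by $p$ on
$\Br(Y)$. This map is surjective by Lemma~\ref{le:coh}~(iii). So the class of
$\stkg_1$ vanishes, and $\stkg_1$ has a global object.

{\em Second step.}
The local lifts to $\stkg_{m+1}$ of a global object of $\stkg_m$ form a gerbe
with automorphism groups $N_m/N_{m+1}$. The map $1+\varpi^ma\mapsto\bar a$
identifies these groups with $\shs/\sho_Y\simeq B\Omega^1$. The identification
is compatible with all isomorphisms, since these induce the identity on $\shs$.
By Lemma~\ref{le:coh}~(i) we have $H^2(Y;B\Omega^1)=0$, so a global lift exists.

{\em Third step.}
We have obtained locally free algebras $\Lambda_m$ on $\shx_{\sho_K/\varpi^m}$,
together with isomorphisms $\Lambda_{m+1}/\varpi^m\simeq\Lambda_m$. By
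Grothendieck's existence theorem they come from a locally free algebra
$\Lambda_\infty$ on $\shx_{\sho_K}$, and $\Lambda_\infty/\varpi\simeq\shs$.

For a local object of $\stkg$, the determinant of the map
$\Lambda\otimes\Lambda^{\mathrm{op}}\to\shend_\shr(\Lambda)$ is invertible in
$\shr[1/p]$. It is therefore $\varpi^c$ times a unit, and $c$ is constant
because $Y$ is connected and $\stkg$ is a gerbe. Looking at $\Lambda_{c+1}$, we
see that the determinant for $\Lambda_\infty$ has the same form in a
neighbourhood of $Y$. By properness this neighbourhood is all of
$\shx_{\sho_K}$. Hence $\Lambda_\infty[1/p]$ is an Azumaya algebra.
\end{proof}

Such an order has rank $p^{2n}$, and its Chern classes may be computed on $Y$.
The map $F_*$ multiplies rational cycle classes of codimension $j$ by
$p^{2n-j}$, so the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq:GRR}
\ch(\sho_Y^{1/p})\,\td(Y)=\sum_jp^{2n-j}\td_j(Y).
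\end{equation}
Since $c_1(Y)=0$, we get in particular
\begin{equation}\label{eq:disc}
c_2(\sho_Y^{1/p})=\frac{p^{2n}(1-p^{-2})}{12}\,c_2(Y).
\end{equation}

\section{Splitting bundles vs. Frobenius direct images}\label{se:vs}

By Lemma~\ref{le:split}, the generic fibre of a Frobenius order becomes the
endomorphism algebra of a bundle $M$ on a resolution of a Lagrangian. We shall
bound the instability of $M$ by comparing it with a Frobenius direct image.

\subsection{Instability}
The following estimate is a variant of those of X.~Sun~\cite{XSun}, and it uses
the same canonical filtration. We include a proof, since $\Omega_Z^1$ is not
assumed to be semistable.

\begin{proposition}\label{pr:frob}
Let $Z$ be an $\eps$-positive polarized resolution of dimension $n$ over $k$,
and let $N$ be a line bundle on $Z$. If $\eps>0$, all the Harder--Narasimhan
slopes of $F_*N$ lie within $n\eps$ of $\mu(F_*N)$. If $\eps<0$, then $F_*N$ is
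stable.
\end{proposition}

\begin{proof}
Let $J$ be the kernel of the multiplication
$\sho_Z\otimes_{\sho_Z^p}\sho_Z\to\sho_Z$, and filter
$F^*F_*N=\sho_Z\otimes_{\sho_Z^p}N$ by the powers of $J$. In local coordinates
$J$ is generated by the elements $z_i\otimes1-1\otimes z_i$. The associated
graded sheaf is $N\otimes\mathcal T$, where $\mathcal T$ is the quotient of
$\mathrm{Sym}\,\Omega^1_Z$ by the ideal generated by the $p$-th powers of
$1$-forms. For a vector field $v$, the operator $v\otimes1$ lowers the
filtration by one and induces the contraction with $v$ on $\mathcal T$.

Let $G\subset F_*N$ be a saturated subsheaf of rank $s$, with $0<s<p^n$. The
operators $v\otimes1$ preserve $F^*G$, so
$\mathrm{gr}\,F^*G\subset N\otimes\mathcal T$ is stable under contractions.
Choose a general curve $\Gamma$, along which $G$ is a subbundle, and which meets
the open set where $\mathrm{gr}\,F^*G$ is a subbundle. Let $g$ be its genus.

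Let $\pi\colon\Gamma\to\Gamma\subset Z$ be the $e$-th power of Frobenius. Every
quotient bundle of $\pi^*\Omega^1_Z$ has slope at least $-p^e\eps$. Hence
$\pi^*\Omega^1_Z$ becomes globally generated after a twist by a line bundle of
degree $\lceil p^e\eps\rceil+2g$. Choose $n$ generically independent sections of
this twist and saturate their successive spans. We get a full flag of subbundles
of $\pi^*\Omega^1_Z$, whose quotients $A_1,\dots,A_n$ satisfy
$$
\lambda_i:=p^{-e}\deg A_i\geq-\eps-(2g+1)p^{-e}.
$$
For large $e$ we thus have $\lambda_i\geq-2\eps$ if $\eps>0$, and $\lambda_i>0$
if $\eps<0$.

Let $\theta_1,\dots,\theta_n$ be a local basis adapted to the flag. In each
degree, order the monomials $\theta^a$ lexicographically by $(a_n,\dots,a_1)$.
The span of the monomials up to a given one does not depend on the adapted
basis. This refines the filtration of $\pi^*F^*F_*N$ to one with quotients
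$$
\pi^*N\otimes A_1^{a_1}\otimes\dots\otimes A_n^{a_n},
\qquad a\in\{0,\dots,p-1\}^n.
$$
Let $\Sigma$ be the set of those $a$ for which the corresponding graded piece of
$\pi^*F^*G$ is non-zero. It has $s$ elements, namely the leading exponents of
the homogeneous elements of $\pi^*\mathrm{gr}\,F^*G$ at the generic point.
Suppose that such an element has leading exponent $a$ with $a_i>0$. Since
$a_i<p$, the leading exponent of its derivative with respect to $\theta_i$ is
obtained by lowering $a_i$ by one. Hence $\Sigma$ meets every line parallel to a
coordinate axis in an initial segment.

Taking degrees gives
$$
p\deg G\leq\sum_{a\in\Sigma}\Big(\deg N+\sum_ia_i\lambda_i\Big),\qquad
p\,\mu(F_*N)=\deg N+\frac{p-1}2\sum_i\lambda_i.
$$
Therefore
$$
\deg G-s\,\mu(F_*N)\leq-\frac1p\sum_i\lambda_iw_i,
\qquad\text{where } w_i=\sum_{a\in\Sigma}\Big(\frac{p-1}2-a_i\Big).
$$
An initial segment of length $j$ in the $i$-th direction contributes $j(p-j)/2$
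to $w_i$. So $0\leq w_i\leq\frac p2\min(s,p^n-s)$, and some $w_i$ is positive
because $0<s<p^n$. If $\eps<0$, it follows that $\mu(G)<\mu(F_*N)$. If $\eps>0$,
we get
$$
\deg G-s\,\mu(F_*N)\leq n\eps\min(s,p^n-s),
$$
which bounds the slopes of both $G$ and $F_*N/G$ as required.
\end{proof}

Now let $\Lambda$ be a sheaf of Frobenius orders on $\shx_{\sho_K}$. Let $\shz$
be a smooth projective $\sho_K$-scheme of relative dimension $n$, endowed with
line bundles $H_0,\dots,H_{n-2}$ and with a morphism
$f\colon\shz\to\shx_{\sho_K}$. Assume that on the special fibre these data are
part of an $\eps$-positive polarized resolution $Z_0\to L_0$ of a subvariety
$L_0\subset Y$.

\begin{proposition}\label{pr:lattice}
Suppose that $f^*\Lambda[1/p]\simeq\shend M$ for a vector bundle $M$ on $Z_K$.
\begin{itemize}
\item[(i)] If $\eps>0$, then
$\mu_{\max}(M)-\mu_{\min}(M)\leq2n\eps+(f^*D\cdot\Gamma)/p$.
\item[(ii)] If $\eps<0$ and $D=0$, then $M$ is stable.
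\end{itemize}
Both statements remain true over $\overline K$.
\end{proposition}

\begin{proof}
Take a torsion-free coherent extension of $M$ to $\shz$. Let $\shm$ be the
reflexive hull of the $f^*\Lambda$-module which it generates in $M$. Then
$\shm_0=\shm/\varpi\shm$ is torsion-free of rank $p^n$ on $Z_0$, and it is a
module over $f^*\sho_Y^{1/p}$.

Let $E=k(Z_0)=k(L_0)$. The generic stalk of $f^*\sho_Y^{1/p}$ is a local
Artinian $E$-algebra with residue field $E^{1/p}$, and $[E^{1/p}:E]=p^n$ because
$\dim L_0=n$. The generic stalk of $\shm_0$ also has dimension $p^n$ over $E$.
So it has length one, and we may identify it with $E^{1/p}$. In this way
$\shm_0$ becomes a subsheaf of the constant sheaf $E^{1/p}$ which is stable
under multiplication by $f^{-1}\sho_{L_0}^{1/p}$.

The reflexive hull of $\shm'=\sho_{Z_0}^{1/p}\cdot\shm_0$ is an invertible
$\sho_{Z_0}^{1/p}$-module, \emph{i.e.} it is $F_*N$ for a line bundle $N$. Let
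$\Spec A\subset L_0^\circ$ be an affine open set, with inverse image $\Spec A'$,
on which $D$ has an equation $\delta$. From $\delta A'\subset A$ we get
$\delta^{1/p}A'^{1/p}\subset A^{1/p}$, and hence
$$
\delta^{1/p}\shm'\subset\shm_0\subset\shm'.
$$
So, on $f^{-1}(L_0^\circ)$ and outside codimension $2$, the sheaf $\shm_0$ lies
between $F_*(N(-f^*D))$ and $F_*N$. It follows that
$$
\mu_{\min}\big(F_*(N(-f^*D))\big)\leq\mu_{\min}(\shm_0)\leq
\mu_{\max}(\shm_0)\leq\mu_{\max}(F_*N).
$$
The slopes of the two direct images differ by $(f^*D\cdot\Gamma)/p$. By
Proposition~\ref{pr:frob}, statement (i) holds for $\shm_0$. So does (ii), since
for $D=0$ the two direct images coincide.

Finally, the saturation in $\shm$ of a subsheaf of $M$ reduces to a subsheaf of
$\shm_0$ of the same rank and degree. Thus (i) and (ii) pass from $\shm_0$ to
$M$. The argument applies over every finite extension of $K$.
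\end{proof}

\subsection{The inequality}

\begin{theorem}\label{th:main}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq4$, and let
$L\subset X$ be an irreducible Lagrangian subvariety which is not uniruled.
Denote by $\nu\colon L^\nu\to X$ its normalization. Then
$$
\nu^*c_2(X)\cdot H_1\cdots H_{n-2}\geq0
$$
for all nef Cartier divisors $H_1,\dots,H_{n-2}$ on $L^\nu$.
\end{theorem}

\begin{proof}
By continuity we may assume that the $H_i$ are ample. Choose one more ample
divisor $H_0$. After replacing the $H_i$ by multiples,
Proposition~\ref{pr:miyaoka} provides a polarized resolution $f\colon Z\to L$.
Set
$$
c=f^*c_2(X)\cdot H_1\cdots H_{n-2},\qquad h=H_0\cdot\Gamma>0,\qquad
d=f^*D\cdot\Gamma.
$$
We have to show that $c\geq0$. Fix a rational number $\eps>0$.

Spread out $X$, $\sigma$, $L$ and the resolution over an irreducible
$\overline\Q$-variety, and specialize to a $\overline\Q$-point in a sufficiently
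small open subset. This preserves the numbers $c,h,d$, the relation
$f^*\sigma=0$ and the $\eps$-positivity. We may therefore assume that all the
data are defined over a number field $E\subset\C$.

At almost all primes of $E$ the resolution reduces to an $\eps$-positive
polarized resolution. By Lemma~\ref{le:primes}, after enlarging $E$, infinitely
many of these primes give an admissible model $\shx$ of $X$. Take one of them,
such that its residue characteristic $p$ does not divide the order of the
torsion of $H^3(X;\Z)$. Theorem~\ref{th:order} gives a sheaf of Frobenius orders
$\Lambda$ on $\shx_{\sho_K}$.

Choose an isomorphism $\overline K\simeq\C$ over $E$. By Lemma~\ref{le:split},
after enlarging $K$ we have $f^*\Lambda[1/p]\simeq\shend M$ for a bundle $M$ of
rank $p^n$. Intersection numbers are the same on the two fibres,
so~\eqref{eq:disc} gives
\begin{equation}\label{eq:DeltaM}
\Delta(M)\cdot H_1\cdots H_{n-2}=\frac{p^{2n}(1-p^{-2})}{12}\,c.
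\end{equation}
Combining Theorem~\ref{th:bog} with Proposition~\ref{pr:lattice}~(i) and
dividing by $p^{2n}$, we obtain
$$
\frac{1-p^{-2}}{12}\,h\,c\geq-\Big(2n\eps+\frac dp\Big)^2.
$$
Letting $p$ tend to infinity gives $hc\geq-48n^2\eps^2$. Since $h$ and $c$ do
not depend on $\eps$, we conclude that $c\geq0$.
\end{proof}

From~\eqref{eq:c2} and Example~\ref{ex:sym}~(ii) we deduce:

\begin{corollary}\label{co:smooth}
Let $L$ be a smooth Lagrangian subvariety, of dimension $n\geq2$, in a
projective hyperk\"ahler manifold. If $L$ is not uniruled, then
$$
c_1(L)^2\cdot H_1\cdots H_{n-2}\leq2\,c_2(L)\cdot H_1\cdots H_{n-2}
$$
for all nef divisors $H_i$ on $L$. For every $n$, the statement becomes false if
$2$ is replaced by a smaller constant, even when $K_L$ is ample and all the
$H_i$ equal $K_L$.
\end{corollary}

For example, the signature of a surface is $(c_1^2-2c_2)/3$, and $\PP^2$ is the
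only uniruled surface for which it is positive. So in a projective hyperk\"ahler
fourfold of any deformation type, every smooth Lagrangian surface other than
$\PP^2$ satisfies $K_L^2\leq8\chi(\sho_L)$.

\subsection{The case of equality}

\begin{theorem}\label{th:equality}
In the situation of Corollary~\ref{co:smooth}, suppose that $K_L$ is ample and
that $(2c_2(L)-c_1(L)^2)\cdot K_L^{n-2}=0$. Then:
\begin{itemize}
\item[(i)] for infinitely many primes $p$, the group $\pi_1(L)$ has an
irreducible projective unitary representation of dimension $p^n$;
\item[(ii)] all the rational Pontryagin classes of $L$ vanish.
\end{itemize}
In particular, the inequality $c_1(L)^2\cdot K_L^{n-2}\leq2c_2(L)\cdot K_L^{n-2}$
is strict whenever $K_L$ is ample and $\pi_1(L)$ is finite.
\end{theorem}

\begin{proof}
Repeat the proof of Theorem~\ref{th:main}, using the resolution and the number
$\eps<0$ given by Proposition~\ref{pr:miyaoka}~(ii). The specialization to a
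number field is a smooth deformation, so it does not change the differentiable
manifold $L$. For infinitely many $p$ we get a bundle $M$ of rank $p^n$ on $L$.
It is stable with respect to $K_L$ by Proposition~\ref{pr:lattice}~(ii), and
$\Delta(M)\cdot K_L^{n-2}=0$ by~\eqref{eq:DeltaM}. By the theorem of Uhlenbeck
and Yau~\cite{UY}, a stable bundle attaining equality in Bogomolov's inequality
carries a projectively flat Hermitian metric. Its holonomy is irreducible
because $M$ is stable. This proves (i).

The bundle $\shend M$ is flat, so its Chern character vanishes in positive
degrees. Specializing in $\ell$-adic cohomology, we see that the same holds for
the restriction of $\sho_Y^{1/p}$ to the reduction of $L$. By~\eqref{eq:GRR}, it
follows that $(1-p^{-j})\td_j(X)|_L=0$ for all $j$. Hence $\td(X)|_L=1$. Now
$\log\td(X)$ is a linear combination of the classes $\ch_{2j}(T_X)$, $j\geq1$,
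in which every coefficient is non-zero, and the odd classes $\ch_{2j+1}(T_X)$
vanish. So $T_X|_L$ has trivial rational Chern classes. As a topological bundle,
$T_X|_L\simeq T_L\oplus\Omega^1_L$ is the complexification of the real tangent
bundle of $L$. This proves (ii).
\end{proof}

We do not know whether equality can occur when $K_L$ is ample.

\begin{thebibliography}{99}

\bibitem{AC} E.~Amerik and F.~Campana, \emph{On algebraically coisotropic
submanifolds of holomorphic symplectic manifolds}, arXiv:2205.07958.

\bibitem{Ar} M.~Artin, \emph{Algebraic approximation of structures over complete
local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{BNP} M.~A.~Barja, J.~C.~Naranjo and G.~P.~Pirola, \emph{On the
topological index of irregular surfaces}, J. Algebraic Geom. \textbf{16} (2007).

\bibitem{BPS} F.~Bastianelli, G.~P.~Pirola and L.~Stoppino, \emph{Galois closure
and Lagrangian varieties}, Adv. Math. \textbf{225} (2010).

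\bibitem{BeK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in
positive characteristic}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{BK} S.~Bloch and K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ.
Math. IH\'ES \textbf{63} (1986).

\bibitem{BZ} F.~Bogomolov and Yu.~Zarhin, \emph{Ordinary reduction of K3
surfaces}, Cent. Eur. J. Math. \textbf{7} (2009).

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The
Brauer--Grothendieck group}, Springer, 2021.

\bibitem{Fa} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc.
\textbf{1} (1988).

\bibitem{Gi} J.~Giraud, \emph{Cohomologie non ab\'elienne}, Springer, 1971.

\bibitem{Il} L.~Illusie, \emph{Complexe de de Rham--Witt et cohomologie
cristalline}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem{Ka} M.~Kashiwara, \emph{Quantization of contact manifolds}, Publ. Res.
Inst. Math. Sci. \textbf{32} (1996).

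\bibitem{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann
hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

\bibitem{La} A.~Langer, \emph{Semistable sheaves in positive characteristic},
Ann. of Math. \textbf{159} (2004).

\bibitem{Mac} I.~G.~Macdonald, \emph{Symmetric products of an algebraic curve},
Topology \textbf{1} (1962).

\bibitem{Mar} E.~Markman, \emph{Stable vector bundles on a hyper-K\"ahler
manifold with a rank 1 obstruction map are modular}, arXiv:2107.13991.

\bibitem{Maz} B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)},
Ann. of Math. \textbf{98} (1973).

\bibitem{Mb} R.~Mboro, \emph{Basic remarks on Lagrangian submanifolds of
hyper-K\"ahler manifolds}, arXiv:2201.06135.

\bibitem{Mi} Y.~Miyaoka, \emph{Deformations of a morphism along a foliation and
applications}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math.
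\textbf{46}, Amer. Math. Soc., 1987.

\bibitem{OG} K.~G.~O'Grady, \emph{Rigid stable vector bundles on hyperk\"ahler
varieties of type $K3^{[n]}$}, J. Inst. Math. Jussieu \textbf{23} (2024).

\bibitem{Ot} J.~C.~Ottem, \emph{Nef cycles on some hyperk\"ahler fourfolds},
arXiv:1505.01477.

\bibitem{Po} P.~Polesello, \emph{On quantizations of complex contact manifolds},
arXiv preprint (2012).

\bibitem{HSun} H.~M.~Sun, \emph{Bogomolov's inequality for product type
varieties in positive characteristic}, arXiv:1907.08378.

\bibitem{XSun} X.~Sun, \emph{Direct images of bundles under Frobenius morphism},
Invent. Math. \textbf{173} (2008).

\bibitem{UY} K.~Uhlenbeck and S.-T.~Yau, \emph{On the existence of
Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl.
Math. \textbf{39} (1986).

\bibitem{Ya} S.-T.~Yau, \emph{Calabi's conjecture and some new results in
algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977).

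\end{thebibliography}

\end{document}
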